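\documentclass[leqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{Prime number theorem for narrow extensions of nilsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A44, 37B05, 11N05, 11L20}
\keywords{prime number theorem, nilsystems, Kolmogorov width, skew products, Toeplitz systems}

\begin{abstract}
We give a dynamical condition which implies a prime number theorem, as asked for by Sarnak. It requires that, over small balls of a Diophantine nilfactor, orbit segments of length $n$ stay within mean square distance $(\log n)^{-1-\delta}$ of a linear space of dimension $n^{1/2-\delta}$. In the totally uniquely ergodic case all orbits are then equidistributed along the primes, even in almost all intervals of length $N^\vep$. A regular Toeplitz subshift shows that the exponent of the logarithm is optimal.
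\end{abstract}

\maketitle

\section{Introduction}
Let $T$ be a homeomorphism of a compact metric space $X$. The system $(X,T)$ satisfies a prime number theorem (PNT) when the averages over primes
\begin{equation}\label{pnt}
\frac1{\pi(N)}\sum_{p\le N}f(T^px)
\end{equation}
converge for all $f\in C(X)$ and {\bf all} $x\in X$.

Almost everywhere convergence always takes place \cite{Bo}, \cite{Wi}, but even strict ergodicity does not give it everywhere \cite{Pa}. A PNT is known for rotations \cite{Vi}, nilsystems \cite{GT2}, automatic sequences \cite{MR}, \cite{Mu} and uniquely ergodic analytic Anzai skew products \cite{KLR}. Each of these proofs depends on an explicit description of the system. Sarnak \cite{Sa} asked for a {\bf dynamical} condition implying a PNT. Among Toeplitz subshifts such a condition was found by Fr\k{a}czek, Kanigowski and Lema\'nczyk \cite{FKL}: the mean diameter of the fibers over small pieces of the odometer should tend to zero fast enough.

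A condition on diameters forces the system to be measure-theoretically isomorphic to its base. In this paper we replace the diameter by a Kolmogorov width. The fibers may then be large and may carry complicated dynamics, and nothing is assumed about the way in which the system is built.

Let us first describe the bases. By a {\em nilsystem} $(Z,R)$ we mean $Z=G/\Gamma$ and $R(g\Gamma)=\alpha A(g)\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice, $\alpha\in G$, and $A$ is a unipotent automorphism preserving $\Gamma$. We fix a Riemannian metric on $Z$ and integrate with respect to Haar measure. A {\em horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subset\Z$. These form a lattice, on which we fix a norm. The nilsystem is {\em Diophantine} if, for some $\tau$,
\begin{equation}\label{dioph}
\|\eta(\alpha)\|_{\R/\Z}\gg|\eta|^{-\tau}\quad\text{whenever }\eta\circ A=\eta\neq0 .
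\end{equation}
This holds for almost every $\alpha$. The one-point system is allowed.

Now let $\theta:(X,T)\to(Z,R)$ be a factor map and $f\in C(X)$. For $B\subset X$ and $0<\delta<1/2$ put
\[
w_\delta(f,n,B)=\min_{\dim V\le n^{1/2-\delta}}\ \sup_{x\in B}\ \frac1n\operatorname{dist}\big((f(T^ix))_{0\le i<n},V\big)^2,
\]
where $V$ runs over linear subspaces of the Euclidean space $\C^n$. The {\em mean width} of $f$ is
\[
W_\delta(f,n)=\int_Zw_\delta\big(f,n,\theta^{-1}B(z,n^{-1/\delta})\big)\,dz,
\]
with $B(z,r)$ a closed ball. We also assume that $f$ behaves well along arithmetic progressions:
\begin{equation}\label{rat}
f_\xi:=\lim_{n\to\infty}\frac1n\sum_{i<n}e(-i\xi)\,f\circ T^i\ \text{ exists uniformly for each rational }\xi\in\T .
\end{equation}
Here $e(\xi)=\exp(2\pi\sqrt{-1}\,\xi)$, and $q_\xi$ will denote the denominator of $\xi$. Condition~\eqref{rat} is automatic if $T$ is {\em totally uniquely ergodic}, that is, all $T^q$, $q\ge1$, are uniquely ergodic. In that case $f_0=\int f$ and $f_\xi=0$ for $\xi\ne0$.

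The next two results are proved in Sections~\ref{s:A} and~\ref{s:B}. The second is our main theorem.

\begin{thma}
There are a regular Toeplitz subshift and a continuous function $f$ on it satisfying~\eqref{rat} such that $W_{1/4}(f,n)=O(1/\log n)$ over the one-point base, while the averages~\eqref{pnt} diverge at some point.
\end{thma}

\begin{thmb}
Let $(X,T)$ be an extension of a Diophantine nilsystem. Suppose that $f\in C(X)$ satisfies~\eqref{rat} and is {\bf narrow}, that is, for some $\delta>0$,
\begin{equation}\label{narrow}
W_\delta(f,n)=O\big((\log n)^{-1-\delta}\big).
\end{equation}
Then, uniformly in $x\in X$,
\[
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\sum_{q\ge1}\frac{\mu(q)}{\varphi(q)}\sum_{q_\xi=q}f_\xi(x).
\]
If $T$ is totally uniquely ergodic then the limit is $\int f$, and for every $\vep>0$
\begin{equation}\label{short}
\frac1{\pi(N)}\sum_{k\ge0}\Big|\sum_{\substack{p\le N\\ kH<p\le(k+1)H}}\Big(f(T^px)-\int f\Big)\Big|\longrightarrow0
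\end{equation}
uniformly in $x\in X$ and $H\ge N^\vep$.
\end{thmb}

So a PNT holds as soon as the narrow functions satisfying~\eqref{rat} span a dense subspace of $C(X)$. This property is invariant under topological conjugacy and does not refer to primes. No speed is needed in~\eqref{rat}. The intervals in~\eqref{short} can be much shorter than those in which the primes themselves can be counted. The following applications are derived in Appendix~\ref{s:app}.

\begin{corc}
Let $(Z,R)$ be a Diophantine nilsystem and let $(X,T)$ be a totally uniquely ergodic system of one of the following kinds.
\begin{itemize}
\item[(a)] $T(z,y)=(Rz,T_zy)$, where $y$ lies in a compact $d$-dimensional manifold, $T_zy$ is H\"older in $z$ uniformly in $y$, and the maps $T_{R^{n-1}z}\circ\dots\circ T_z$ have Lipschitz constants $O(n^\lambda)$ with $\lambda d<1/2$.
\item[(b)] $T(z,y)=(Rz,S_{\phi(z)}y)$, where $(S_u)$ is {\bf any} continuous flow on a compact metric space and $\phi:Z\to\R$ is H\"older, with Birkhoff sums uniformly $O(n^\lambda)$, $\lambda<1/2$.
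\item[(c)] $(X,T)$ is a subshift extending $(Z,R)$ and, for some $C$ and $\lambda<1/2$, the points over any ball of radius $n^{-C}$ display $O(n^\lambda)$ words on $[-n,n]$.
\end{itemize}
Then every orbit is equidistributed along the primes, and~\eqref{short} holds for all $f\in C(X)$.
\end{corc}

Case (a) contains the projective actions of H\"older $SL_2(\R)$-cocycles growing at most like $n^{1/4-\vep}$ and, for $\lambda=0$, H\"older extensions by compact Lie groups. In (b) the flow may have positive entropy. The closest earlier PNT is that of Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR}, in which base and fiber are circles and the cocycle is analytic. For M\"obius disjointness of skew products of low regularity see \cite{dF}, \cite{LW}.

We should say what is not proved. We do not know whether the exponent $1/2$ in the dimension can be raised. Liouville bases and odometer bases are not treated, so Theorem~B does not contain the theorems of \cite{FKL}, \cite{KLR} or \cite{Mu}. The problem for horocycle flows \cite{FKR}, \cite{SU} also remains open.

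Here is the plan of the proof of Theorem~B. Narrowness bounds the correlation of an orbit with any sequence by a quadratic form whose coefficients depend only on the base. For bilinear sequences we show that these coefficients can be replaced by their means (Proposition~\ref{p:det}). The form then becomes a Fourier multiplier of small mass, and we estimate it on Farey arcs, using a different $n$ for each range of denominators. In Proposition~\ref{p:det} the equation $m'k'-mk=s$ is viewed as a graph on primitive vectors $(m,k')$ and a trace is taken. This idea comes from OpenAI's work on prime predecessors \cite{OA}, see also Lichtman \cite{Li}. There the trace is controlled through divisibility by small primes, while here it is controlled by the dynamics of the base.

Throughout, $\rho_P$ is the indicator of the integers with no prime factor below $P$, and $V(P)=\prod_{p<P}(1-1/p)\asymp1/\log P$. We write $L=\log N$ and $\widehat h(\beta)=\sum_th(t)e(-t\beta)$. Lipschitz norms include the supremum norm. The standard sieve estimates that we use can be found in \cite{FI}.

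\section{A Toeplitz subshift of small width without a PNT (proof of Theorem~A)}\label{s:A}
Let $P_1=7$, $P_{k+1}=P_k^2$ and
\[
A_k=\{t\in\Z:\ t\equiv\pm2 \bmod 5,\ \rho_{P_k}(t)=1\},\qquad x=\sum_{k\ge1}(-1)^{k-1}\one_{A_k}.
\]
The periodic sets $A_k$ decrease to $\emptyset$ and their densities tend to $0$. Outside $A_k$, the sequence $x\in\{0,1\}^\Z$ agrees with a periodic one. Hence $x$ is regular Toeplitz, and $f(y)=y(0)$ satisfies~\eqref{rat} on its orbit closure. For a prime $p\in[P_k,P_{k+1})$ we have $x(p)=1$ exactly when $k$ is odd and $p\equiv\pm2\bmod5$. So the averages~\eqref{pnt} accumulate both at $0$ and at $1/2$.

To estimate the width, let $D=n^{1/10}$ and let $I$ be any interval of $n$ integers. For $P\le D$ put $u=\log D/\log P$. Selberg's sieve gives $\ell(t)=\sum_{d\mid t}\lambda_d$, with $\lambda_d$ supported on $d\le D$, such that $\ell=1$ where $\rho_P=1$ and
\[
\sum_{t\in I}\ell(t)^2=nV(P)\big(1+O(e^{-u})\big)+O(D^2).
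\]
By the fundamental lemma, $\sum_{t\in I}\rho_P(t)$ obeys the same formula. Therefore
\[
\frac1n\sum_{t\in I}(\ell(t)-\rho_P(t))^2\ll\frac{ue^{-u}}{\log n}+\frac{D^2}n .
\]
In the series for $x$, replace $\rho_{P_k}$ by the corresponding $\ell$ when $P_k\le D$, and drop the other terms. The values of $u$ form a geometric progression. The dropped tail is bounded by $\rho_D$, whose mean on $I$ is $O(1/\log n)$. By the triangle inequality the total mean square error is $O(1/\log n)$. The new sequence lies in the span of the sequences $e(\xi t)$, $q_\xi\le5D$. This space is shift invariant and has dimension at most $n^{1/4}$ for large $n$. Theorem~A follows.\qed

\section{Equidistribution in the base}\label{s:nil}
From now on $(Z,R)$ is Diophantine, $z_t=R^tz$, and $N$ is large. All estimates are uniform in $z\in Z$. The map $R^t$ has Lipschitz constant $(2+|t|)^{O(1)}$.

We have $z_t=\gamma(t)\Gamma$ with $\gamma(t+1)=\alpha A(\gamma(t))$. The sequence $\gamma$ is polynomial for a fixed rational filtration, namely the trace on $G$ of the lower central series of $G\rtimes_A\R$. Put $\partial\eta=\eta\circ A-\eta$ and let $\Delta$ be the difference operator in $l$. If $\partial^j\eta=0$, $j\geq1$, then $\partial^{j-1}\eta$ is $A$-invariant and
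\begin{equation}\label{diff}
\Delta^j\,\eta(\gamma(t+lD))=D^j\,(\partial^{j-1}\eta)(\alpha)\quad\text{for all }t,D\in\Z.
\end{equation}
For a real polynomial $F$ let $\|F\|_{C^\infty[n]}=\max_{j\ge1}n^j\|\Delta^jF(0)\|_{\R/\Z}$. We use the following theorem. Part (i) is due to Green and Tao \cite{GT1} and part (ii) is the main theorem of Leng \cite{Le}.

\begin{Th}\label{t:nil}
For a filtered nilmanifold $G'/\Gamma'$ of step $s$ there is $C$ with the following property. Let $B>10$ and $n>B^C$. Let $\gamma'$ be a polynomial sequence and $\Phi$ a function of mean zero and Lipschitz norm at most $B$, with $|\sum_{l\le n}\Phi(\gamma'(l)\Gamma')|\ge n/B$. Let $\mathcal E$ be the set of horizontal characters with $|\eta|\le B^C$ and $\|\eta\circ\gamma'\|_{C^\infty[n]}\le B^C$. Then:
\begin{itemize}
\item[(i)] $\mathcal E\ne\{0\}$;
\item[(ii)] if $\Phi(gy)=e(\lambda(g))\Phi(y)$ for $g$ in the last term $G'_{(s)}$ of the lower central series, where $\lambda$ is a frequency with $0<|\lambda|\le B$, then $\lambda$ vanishes on all iterated commutators $[g_1,\dots,g_s]$ of elements of $\bigcap_{\eta\in\mathcal E}\ker\eta$ (on this kernel itself if $s=1$).
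\end{itemize}
\end{Th}

\begin{Lemma}\label{l:eq}
There is $c_0>0$ such that $|\sum_{t\in I}e(\xi t)\Phi(z_t)|\le N^{1-c_0}$ whenever $I$ is an interval of length at most $10N$, $q_\xi\le N^{c_0}$, and $\Phi$ has mean zero and Lipschitz norm at most $N^{c_0}$.
\end{Lemma}
\begin{proof}
Otherwise the average of $\Phi(z_t)$ has modulus at least $N^{-2c_0}$ on a progression with difference $q_\xi$ and at least $N^{1/2}$ terms. By Theorem~\ref{t:nil}(i) and~\eqref{diff}, some invariant $\eta\ne0$ of size $N^{O(c_0)}$ has $\|\eta(\alpha)\|_{\R/\Z}\le N^{O(c_0)-1/2}$. For small $c_0$ this contradicts~\eqref{dioph}.
\end{proof}

Fix a small $\kappa>0$ and let
\begin{equation}\label{MK}
N^\kappa\le M\le N^{1/2-\kappa},\qquad N\le MK\le2N,
\end{equation}
so that $K/M\ge N^{2\kappa}$. For a horizontal character $\eta$ put $\widehat\Phi(\eta)=\int_Z\Phi\,e(-\eta)$.

\begin{Prop}\label{p:eq}
There is $c_1=c_1(Z,R,\kappa)>0$ with the following property. Let $D_1,\dots,D_k$, $k\le4$, be binary quadratic forms with integer coefficients of size at most $N^{c_1}$. Assume that $D_1^j,\dots,D_k^j$ are linearly independent for each $j\ge2$. Then all but $M^2N^{-c_1}$ integer points $\bu\in[0,2M]^2$ satisfy
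\[
\Big|\sum_{l\in I}\prod_{i=1}^k\Phi_i(z_{t_i+lD_i(\bu)})\Big|\ll\frac KM\Big(N^{-c_1}+\sum_{\substack{\sum_iD_i\eta_i=0\\|\eta_i|\le N}}\prod_{i=1}^k|\widehat\Phi_i(\eta_i)|\Big)
\]
for all $t_i\in\Z$, all intervals $I$ of length at most $2K/M$ and all $\Phi_i$ of Lipschitz norm at most $N^{c_1}$. Here $\sum_iD_i\eta_i=0$ is meant as an identity of forms.
\end{Prop}
\begin{proof}
Call $\eta=(\eta_1,\dots,\eta_k)$ a {\em relation} if $\sum D_i\eta_i=0$. We choose constants $c_4,c_3,c_2,c_1$ in this order, each small in terms of the previous one, with $c_4\le\kappa/2$.

Suppose that $\eta$ is not a relation and $|\eta|\le N^{c_3}$. Let $j$ be minimal with $\partial^j\eta_i=0$ for all $i$, and put $\eta_i'=\partial^{j-1}\eta_i$. By~\eqref{diff}, whatever the $t_i$ are,
\[
\Delta^j\sum_i\eta_i\big(\gamma(t_i+lD_i(\bu))\big)=F_\eta(\bu):=\sum_iD_i(\bu)^j\eta'_i(\alpha).
\]
The form $\sum D_i^j\eta_i'$ is not zero: for $j\ge2$ by independence, and for $j=1$ since $\eta$ is not a relation. So its value $\eta'$ at $(1,b)$ is non-zero for some integer $0\le b\le2j$. This $\eta'$ is invariant and has size $N^{O(c_3)}$.

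Cover the integer points of $[0,2M]^2$ by $O(M)$ segments $\{(v,v_0+bv):0\le v\le2M\}$. On each of them $F_\eta$ is a polynomial of degree $2j$ with leading coefficient $\eta'(\alpha)$. By Dirichlet's theorem and~\eqref{dioph}, for $1\le h\le N^{c_4}$ the number $h\eta'(\alpha)$ is within $q^{-2}$ of a reduced fraction with denominator $q\in[M^{1/(2\tau)},M]$. The inequalities of Weyl and Erd\H{o}s--Tur\'an show that $F_\eta$ has discrepancy $O(N^{-c_4})$ on each segment. After discarding $M^2N^{O(c_3)-c_4}$ points $\bu$, we thus have $\|F_\eta(\bu)\|_{\R/\Z}\ge N^{-c_4}$ for all such $\eta$.

Fix one of the remaining points. We may assume that $|I|\ge N^\kappa$, since otherwise the trivial bound suffices. If Theorem~\ref{t:nil} is applied with $B=N^{c_2}$ to the sequence $(\gamma(t_i+lD_i(\bu)))_i$, $l\in I$, then $\mathcal E$ consists of relations. Its common kernel therefore contains
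\begin{equation}\label{kernel}
\big(\exp(D_i(\mathbf v)E)\big)_{i\le k}\quad\text{for all }\mathbf v\in\R^2,\ E\in\operatorname{Lie}(G).
\end{equation}

Let $s$ be the step of $G$. Take Fej\'er means of order $N^{20c_1}$ along the central torus $G_{(s)}/(\Gamma\cap G_{(s)})$. Up to a uniform error $O(N^{-c_1})$, this writes $\Phi_1\otimes\dots\otimes\Phi_k$ as a sum of $N^{O(c_1)}$ functions with frequencies $\lambda=(\lambda_1,\dots,\lambda_k)$, all frequencies and Lipschitz norms being $N^{O(c_1)}$. Suppose that a term with $\lambda\ne0$ has average of modulus at least $N^{-c_2}$ over $I$. By Theorem~\ref{t:nil}(ii) and~\eqref{kernel},
\[
\sum_iD_i(\mathbf v)^s\lambda_i\big(\exp[E_1,\dots,E_s]\big)=0\quad\text{for all }\mathbf v,E_1,\dots,E_s,
\]
that is, $\sum D_i^s\lambda_i=0$. For $s\ge2$ this is impossible. Hence we may replace each $\Phi_i$ by its average over the central torus and pass to $G/G_{(s)}$, which changes neither the horizontal characters nor the numbers $\widehat\Phi_i(\eta)$. After boundedly many steps $s=1$. Then only relations can contribute, and we bound their contribution trivially.
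\end{proof}

\section{Correlations of bilinear sequences}\label{s:bil}
Let $M,K$ satisfy~\eqref{MK}. By a {\em bilinear sequence} we mean
\[
g(t)=\sum_{mk=t}a_mb_k,
\]
where $0\le a_m\le1$ is supported on the primes of $[M,2M]$, and $0\le b_k\le\rho_M(k)$ is supported on $[K,2K]$. In this section implied constants may depend on $\kappa$. In particular $g=O(1)$.

\subsection{Independence from the base}
\begin{Prop}\label{p:det}
There is $c=c(Z,R,\kappa)>0$ with the following property. Let $1\le S\le N^c$ and $\sigma\ge N^{-c}$. Let $\Phi_s$, $|s|\le S$, be functions on $Z$ of mean zero and Lipschitz norm at most $N^c$, with $\sum_s\|\Phi_s\|_2^2\le\sigma^2$. Then every bilinear sequence $g$ satisfies
\[
\Sigma:=\sum_{|s|\le S}\sum_t\Phi_s(z_t)g(t)g(t+s)\ll N^{1+o(1)}S^{1/4}\sigma .
\]
\end{Prop}
\begin{proof}
We take $c$ much smaller than $c_0$, $c_1$ and $\kappa$. Compose $\Phi_s$ with the nearest point projection onto the disc of radius $\sigma$, and subtract the mean. This does not increase the $L^2$ norm, and it changes $\Phi_s$ by at most $2\|\Phi_s\|_2^2/\sigma$ in $L^1$. By Lemma~\ref{l:eq}, it changes $\Sigma$ by $O(N\sigma)$. The term $s=0$ is $O(N\sigma)$ by the same lemma. So we assume that $|\Phi_s|\le2\sigma$ and omit $s=0$.

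\smallskip
{\em Step 1: passage to quadruples.} Let $\mathcal V$ be the set of primitive integer vectors in $[M,2M]\times[K,2K]$. If $t=mk$ and $t+s=m'k'$, put $v=(m,k')$ and $w=(m',k)$. Then $t=v_1w_2$ and $s=\det(w,v)$. Both vectors lie in $\mathcal V$, because $m,m'$ are prime and $0<|s|<M$. Thus
\[
\Sigma=\sum_{v,w\in\mathcal V}a_{v_1}b_{v_2}\,a_{w_1}b_{w_2}\,\mathcal K(v,w),\qquad\mathcal K(v,w)=\Phi_{\det(w,v)}(z_{v_1w_2}),
\]
where $\mathcal K=0$ unless $0<|\det(w,v)|\le S$. Note that
\begin{equation}\label{two}
\parbox{0.8\textwidth}{given $v\in\mathcal V$ and $s$, at most two integer vectors $w$ have $\det(w,v)=s$ and $w_1\in[M,2M]$,}
\end{equation}
since any two solutions differ by a multiple of $v$. We also use the identity
\begin{equation}\label{pl}
\det(v,v')\,w=\det(w,v')\,v-\det(w,v)\,v' .
\end{equation}
It shows that $|\det(v,v')|\le4S$ if $\mathcal K(v,w)\mathcal K(v',w)\ne0$ for some $w$. By~\eqref{two} there are $O(NS)$ such pairs $v,v'$. Two applications of the Cauchy--Schwarz inequality give
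\[
|\Sigma|^4\ll N^3S\,\mathcal T,\qquad
\mathcal T=\sum_{v^1,v^2,w^1,w^2}\mathcal K(v^1,w^1)\overline{\mathcal K(v^1,w^2)\mathcal K(v^2,w^1)}\,\mathcal K(v^2,w^2).
\]
It remains to prove that $\mathcal T\ll N^{1+o(1)}\sigma^4$.

\smallskip
{\em Step 2: progressions of quadruples.} Consider a quadruple in which all $s_{ij}=\det(w^j,v^i)$ satisfy $0<|s_{ij}|\le S$. Let $y\in\Z^2$ be the unique vector with $\det(v^1,y)=1$ and $0\le y_1<v^1_1$, and put $\bu=(v^1_1,y_1)$. In the basis $v^1,y$ the four vectors have integer coordinates of size $O(S)$. We call these coordinates the {\em shape}. There are $O(S^6)$ shapes. A shape determines the numbers $s_{ij}$, as well as linear forms $\ell_i,\ell'_j$ with $v_1^i=\ell_i(\bu)$ and $w_1^j=\ell_j'(\bu)$.

The quadruples with a given shape and a given $\bu$ form a {\em class}. A class is obtained from any of its members by the maps $(v_1,v_2)\mapsto(v_1,v_2+lv_1)$, where $l$ runs over an interval of length at most $2K/M$. Along it,
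\[
v^i_1w^j_2=t_{ij}+l\,D_{ij}(\bu),\qquad D_{ij}=\ell_i\ell'_j .
\]
By~\eqref{two}, only $O(1)$ classes have given $\bu$ and $(s_{ij})$. We apply Proposition~\ref{p:eq} to each shape. Its error terms and its exceptional points $\bu$ contribute $N^{1-c_1+O(c)}\le N\sigma^4$ in total. For each $(s_{ij})$, the sum over relations appears with weight $O(M^2\cdot K/M)=O(N)$. There are three kinds of shapes.

If $v^1=v^2$ and $w^1=w^2$, we have one form and the function $|\Phi_s|^4$. The only relation is $0$, so the contribution is $O(N\sum_s\|\Phi_s\|_4^4)=O(N\sigma^4)$.

If exactly one of these equalities holds, we have two non-proportional forms and the functions $|\Phi_s|^2$, $|\Phi_{s'}|^2$. Again the only relation is $0$, and the contribution is $O(N\sum_{s,s'}\|\Phi_s\|_2^2\|\Phi_{s'}\|_2^2)=O(N\sigma^4)$.

\smallskip
{\em Step 3: the remaining shapes.} Now $\ell_1,\ell_2,\ell_1',\ell_2'$ are pairwise non-proportional. Let us check that the powers $D_{ij}^r$ are independent for $r\ge2$. A linear dependence reads $\ell_1^rU_1+\ell_2^rU_2=0$, where $U_1,U_2$ are combinations of $(\ell_1')^r$ and $(\ell_2')^r$. Then $U_1$ is a scalar multiple of $\ell_2^r$. But $\ell_2^r$ has non-zero mixed terms in the variables $\ell_1',\ell_2'$. So $U_1=0$ and $U_2=0$, as required.

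The four forms $D_{ij}$ span a space of dimension three, and~\eqref{pl} gives
\[
s_{22}D_{11}-s_{21}D_{12}-s_{12}D_{21}+s_{11}D_{22}=0 .
\]
Hence the relations are the tuples $(s_{22},-s_{21},-s_{12},s_{11})\zeta$, with $\zeta$ a rational multiple of a horizontal character. Put $\widehat\Phi_s(\eta)=0$ unless $\eta$ is a horizontal character with $|\eta|\le N$. Since $\widehat\Phi_s(0)=0$ and the two middle factors of $\mathcal T$ are conjugated, the contribution is
\[
\ll N\sum_{\zeta\ne0}U(\zeta)^2,\qquad U(\zeta)=\sum_{0<|s|,|s'|\le S}|\widehat\Phi_s(s'\zeta)|\,|\widehat\Phi_{s'}(s\zeta)| .
\]
Use $2ab\le a^2+b^2$ on the non-zero terms and substitute $\eta=s'\zeta$. This gives
\[
\sum_{\zeta\ne0}U(\zeta)\le\sum_{s\neq0}\sum_{0<|\eta|\le N}|\widehat\Phi_s(\eta)|^2\ \#\{s':\ s\eta/s'\text{ is a horizontal character}\}.
\]
Each such $s'$ divides a fixed non-zero coordinate of $s\eta$, so there are $N^{o(1)}$ of them. By Bessel's inequality $\sum_\zeta U(\zeta)\le N^{o(1)}\sigma^2$, which completes the proof.
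\end{proof}

\subsection{Mass on Farey arcs}
Let $Y\ge2$. For rational $\xi\in\T$ with $q_\xi\le Y$, let $I_\xi$ be the arc with center $\xi$ and radius $2/(q_\xi Y)$. These arcs have bounded overlap. Indeed, if the arcs of distinct fractions $a/q$, $a'/q'$ meet, then $0<|aq'-a'q|\le4$ for suitable lifts to $\R$, so the fractions give distinct points of $\mathbb P^1(\mathbb F_5)$.

In the next two lemmas $Y=N^\beta$ with a fixed $0<\beta\le\kappa/4$, and implied constants may depend on $\beta$. It is important that no logarithm is lost.

\begin{Lemma}\label{l:arc}
If $g$ is a bilinear sequence, $q_\xi\le Y$ and $\vep>0$, then
\[
\int_{I_\xi}|\widehat g|^2\ll_\vep q_\xi^{-1+\vep}\,N/L^4 .
\]
\end{Lemma}
\begin{proof}
Put $q=q_\xi$ and $B=N/(qY)$. By duality the integral equals $|\sum_tg(t)e(-\xi t)u(t)|^2$ for a function $u$ on $\R$ with $\|u\|_2=1$ and $\|u'\|_2\ll1/(qY)$. Multiply $u$ by a smooth cutoff equal to $1$ on $[N,8N]$ and supported in $[N/2,9N]$, and substitute $t=e^y$. The resulting function $U(y)$ has $\|U\|_2^2+B^{-2}\|U'\|_2^2\ll1/N$. By Fourier inversion and the Cauchy--Schwarz inequality,
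\[
\int_{I_\xi}|\widehat g|^2\ll\frac1N\int_\R\Big|\sum_{m,k}a_mb_k(mk)^{iv}e(-\xi mk)\Big|^2\frac{dv}{1+(v/B)^2}.
\]
The matrix $(e(-\xi rr'))_{r,r'\bmod q}$ has norm $\sqrt q$. So the square is at most
\[
q\sum_{r\bmod q}\Big|\sum_{m\equiv r}a_mm^{iv}\Big|^2\sum_{r'\bmod q}\Big|\sum_{k\equiv r'}b_kk^{iv}\Big|^2 .
\]
Expand and use $\int y^{iv}(1+(v/B)^2)^{-1}dv=\pi Be^{-B|\log y|}$. We get
\begin{equation}\label{count}
\int_{I_\xi}|\widehat g|^2\ll\frac1Y\sum_{q\mid s}e^{-|s|/(8qY)}\mathcal N(s),\qquad\mathcal N(s)=\sum_{\substack{m'k'-mk=s\\m\equiv m'\bmod q}}a_ma_{m'}b_kb_{k'} .
\end{equation}
Always $\mathcal N(s)\ll N$, so the terms with $s=0$ or $|s|\ge M$ contribute $O(N/Y)$.

For $0<|s|<M$ we have $m\ne m'$. By the Brun--Titchmarsh inequality there are $O(M^2/(\varphi(q)L^2))$ pairs $m,m'$. For each of them $(k,k')=(k_0+lm',k_0'+lm)$, where $l$ lies in an interval of length $O(K/M)$. Modulo a prime $p<M$ with $p\nmid s$, these two linear functions of $l$ have distinct roots. Since $K/M\ge N^{2\kappa}$, the upper bound sieve leaves $O\big(\frac{|s|}{\varphi(|s|)}\frac K{ML^2}\big)$ values of $l$. As $r/\varphi(r)$ is submultiplicative and bounded on average, \eqref{count} is
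\[
\ll\frac q{\varphi(q)^2}\frac N{L^4}+\frac NY .
\]
This suffices, because $q\le Y=N^\beta$.
\end{proof}

The following estimate is essentially known, see \cite{BD}, \cite{RR}.

\begin{Lemma}\label{l:res}
If $h$ is finitely supported on integers free of prime factors $\le Y$, then for $2\le Q\le Y$
\[
\sum_{q_\xi\le Q}\int_{I_\xi}|\widehat h|^2\ll\frac{\log Q}{\log Y}\|h\|_2^2 .
\]
\end{Lemma}
\begin{proof}
By Parseval's identity we may assume that $Q\le Y^{1/4}$. Expand in Dirichlet characters and evaluate the Gauss sums. For every $v\in\R$ and $Q'\le Y$ this gives
\[
\sum_{q_\xi\le Q'}|\widehat h(\xi+v)|^2=\sum_{r\le Q'}G_r(Q')\sum_{\substack{\chi\bmod r\\\text{primitive}}}\Big|\sum_th(t)\chi(t)e(-vt)\Big|^2,
\]
where $G_r(Q')=\frac r{\varphi(r)}\sum_{d\le Q'/r,\,(d,r)=1}\frac{\mu^2(d)}{\varphi(d)}$. From $\frac r{\varphi(r)}=\sum_{d\mid r}\frac{\mu^2(d)}{\varphi(d)}$ we see that $\log(Q'/r)\le G_r(Q')\ll\log Q'$. So the sum for $Q'=Q$ is $O(\log Q/\log Y)$ times the sum for $Q'=Y^{1/3}$. Integrate over $|v|\le2/Y$. The arcs arising from the latter sum are disjoint, and Parseval's identity finishes the proof.
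\end{proof}

\section{A decomposition of the primes}\label{s:dec}
\begin{Lemma}\label{l:dec}
Let $\kappa>0$ be small, $P=N^\kappa$ and $D=N^{\sqrt\kappa}$. For large $N$, the indicator of the primes in $(N,2N]$ equals $\nu-g$ up to an error of $\ell^1$ norm $O(\kappa N/L)$, with an absolute implied constant. Here:
\begin{itemize}
\item[(i)] $\nu(t)=\one_{(N,2N]}(t)\sum_{q_\xi\le D}\gamma_\xi e(\xi t)$, with $|\gamma_\xi|\le V(P)/\varphi(q_\xi)$, and $\gamma_\xi=V(P)\mu(q_\xi)/\varphi(q_\xi)$ for $q_\xi<P$;
\item[(ii)] $g$ is a sum of $O_\kappa(L)$ bilinear sequences supported in $(N,2N]$, $g\ll_\kappa\rho_P$, and $\widehat g(\xi)=\frac{\mu(q_\xi)}{\varphi(q_\xi)}\widehat g(0)+o(N/L)$ for each fixed rational $\xi$.
\end{itemize}
\end{Lemma}
\begin{proof}
By Buchstab's identity, the indicator of the primes on $(N,2N]$ is
\[
\rho_P(t)-\sum_{\substack{mk=t,\ m\text{ prime}\\P\le m\le\sqrt{2N}}}\rho_m(k).
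\]
Divide the pairs $(m,k)$ into boxes $[M,(1+\kappa^2)M)\times[K,(1+\kappa^2)K)$, starting from $M=P$. We make three changes, estimating each by the upper bound sieve.

First, discard the boxes with $M>N^{1/2-\kappa}$. This costs $O(\sum_mN/(mL))=O(\kappa N/L)$. Second, discard the boxes for which $N<MK\le2N/(1+\kappa^2)^2$ fails. The affected integers $t$ have $\rho_P(t)=1$ and lie within $O(\kappa^2N)$ of $N$ or $2N$, so this costs $O(\kappa^2N/\log P)=O(\kappa N/L)$. Third, replace $\rho_m(k)$ by $\rho_M(k)$. In the new terms $k$ has a prime factor $m'\in[m/2,m)$, so this costs $O_\kappa(\sum_{m,m'}N/(mm'L))=O_\kappa(N/L^2)$.

The remaining boxes define $g$. The formula for $\widehat g(\xi)$ follows from the prime number theorem in arithmetic progressions, applied to $m$.

To approximate $\rho_P$ we use a Fourier integral, as in \cite{GT3}. With Ramanujan sums $c_q$,
\[
\rho_P(t)=V(P)\prod_{p<P}\Big(1-\frac{c_p(t)}{p-1}\Big)=V(P)\sum_{q\mid\prod_{p<P}p}\frac{\mu(q)}{\varphi(q)}c_q(t).
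\]
Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$, and let $u=\kappa^{-1/2}$. Define $\nu$ on $(N,2N]$ by inserting the factor $1-\chi(\log q/\log P-u)$ in the last sum. Then (i) holds.

We can write $\chi(y)=\int\Theta(v)e^{(1+iv)y}dv$ with a Schwartz function $\Theta$. For $s=(1+iv)/\log P$ and $t\in(N,2N]$ we obtain
\begin{align*}
|\rho_P(t)-\nu(t)|&\le e^{-u}V(P)\int|\Theta(v)|\prod_{p<P}\Big|1-\frac{p^sc_p(t)}{p-1}\Big|\,dv\\
&\ll e^{-u}\int|\Theta(v)|\prod_{p<P,\ p\mid t}|1-p^s|\,dv .
\end{align*}
A multiplicative function $h$ with $0\le h(p^j)\le4$ satisfies $\sum_{t\le2N}h(t)\ll\frac NL\exp\sum_{p\le2N}h(p)/p$, see \cite[Chapter~0]{HT}. Moreover $\sum_{p<P}|1-p^s|/p\le4\log(2+|v|)+O(1)$. Hence the $\ell^1$ error is $O(e^{-u}N/\log P)=O(\kappa N/L)$.
\end{proof}

\section{Narrow extensions satisfy a PNT (proof of Theorem~B)}\label{s:B}
We may assume that $|f|\le1$ and, since decreasing $\delta$ weakens~\eqref{narrow}, that $\delta<1/4$. Fix $\vep>0$. Let $x\in X$, $z=\theta(x)$ and $H\ge N^\vep$. Let $\omega:\Z\to\C$, $|\omega|\le1$, be constant on each interval $(kH,(k+1)H]$. Put
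\[
F(t)=\omega(t)f(T^tx)\one_{[-4N,4N]}(t).
\]
All estimates will be uniform in $x$, $H$ and $\omega$. Inner products and norms of sequences are those of $\ell^2(\Z)$.

\subsection{From the width to a quadratic form}
\begin{Lemma}\label{l:width}
There is $c=c(Z,R,\delta,\vep)>0$ such that for $2\le n\le N^c$ there are operators $0\le\cA_y\le1$ on $\ell^2(\Z)$, $y\in Z$, with the following properties.
\begin{itemize}
\item[(i)] $\cA_y(t,t+s)=\Phi_s(R^ty)$, where $\Phi_s$ has Lipschitz norm $n^{O(1)}$ and vanishes for $|s|\ge n$.
\item[(ii)] $\int\cA_y\,dy$ is the Fourier multiplier with symbol $\fm(v)=\sum_se(sv)\int\Phi_s\ge0$, and $\sum_{q_\xi\le Q}\sup_{I_\xi}\fm\ll n^{1/2-\delta}$ whenever $Q\le\min(Y,\sqrt n)$.
\item[(iii)] For every $h$ supported in $[0,3N]$,
\[
|\langle F,h\rangle|\ll\sqrt N\,\langle\cA_zh,h\rangle^{1/2}+\sqrt N\,(\log n)^{-(1+\delta)/2}\|h\|_2 .
\]
\end{itemize}
\end{Lemma}
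\begin{proof}
Take a partition of unity $(\psi_i)$ on $Z$ subordinate to $n^{O(1)}$ balls $B_i$ of radius $\frac12n^{-1/\delta}$, with Lipschitz norms $n^{O(1)}$. Let $E_i$ be the orthogonal projection onto a subspace of $\C^n$ which realizes $w_i=w_\delta(f,n,\theta^{-1}B_i)$. Put $E(y)=\sum\psi_i(y)E_i$ and $w(y)=\sum\psi_i(y)w_i$. If $\psi_i(y)\ne0$ then $B_i\subset B(y,n^{-1/\delta})$. Hence $\int w\le W_\delta(f,n)$.

Let $J_th=(h(t+i))_{0\le i<n}$, so that $\frac1n\sum_tJ_t^*J_t=1$, and define
\[
\cA_y=\frac1n\sum_tJ_t^*E(R^ty)J_t .
\]
Then $0\le\cA_y\le1$, and (i) holds with $\Phi_s(y)=\frac1n\sum_iE(R^{-i}y)_{i,i+s}$.

The trigonometric polynomial $\fm$ has degree less than $n$, and $\int\fm=\frac1n\int\operatorname{tr}E\le n^{-1/2-\delta}$. Enlarge each arc $I_\xi$, $q_\xi\le Q$, to radius at least $1/n$. The enlarged arcs $I$ still have bounded overlap, and $\sup_I\fm\le n\int_I\fm+\int_I|\fm'|$. Bernstein's inequality $\int|\fm'|\le2\pi n\int\fm$ now gives (ii).

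Finally,
\[
\langle F,h\rangle=\langle\cA_zF,h\rangle+\frac1n\sum_{-n<t\le3N}\big\langle(1-E(z_t))J_tF,J_th\big\rangle .
\]
The first term is at most $\|F\|_2\langle\cA_zh,h\rangle^{1/2}$. If $\omega$ is constant on $[t,t+n)$, then $\frac1n\|(1-E(z_t))J_tF\|^2\le w(z_t)$ by convexity. For the $O(nN^{1-\vep}+n)$ other values of $t$ we use the bound $1$. By Lemma~\ref{l:eq} and~\eqref{narrow}, these bounds add up to $O(N(\log n)^{-1-\delta})$. The Cauchy--Schwarz inequality gives (iii).
\end{proof}

\subsection{Large denominators}
Fix $\kappa>0$, small in terms of $Z,R,\delta,\vep$, and take $\nu$ and $g=\sum_ig_i$ from Lemma~\ref{l:dec}, the $g_i$ being bilinear. Let $Q_0$ be a large constant. In this subsection implied constants may depend on $\kappa$ but not on $Q_0$. Given $Y$, put
\[
Q_j=\min\big(Q_0^{(1+\delta)^j},Y\big),\qquad n_j=\lceil Q_j^2\rceil\qquad(1\le j\le J),
\]
where $J$ is the first index with $Q_J=Y$. We say that $\xi$ has {\em level} $j\geq1$ if $Q_{j-1}<q_\xi\le Q_j$, and level $0$ if $q_\xi\le Q_0$. At level $j\ge1$ we use Lemma~\ref{l:width} with $n=n_j$. Then
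\begin{equation}\label{level}
Q_{j-1}\ge Q_j^{1-\delta},\qquad\sum_{q_\xi\le Q_j}\sup_{I_\xi}\fm\ll Q_j^{1-2\delta}.
\end{equation}
We will split each of $\nu$ and $g$ into pieces $h_0,\dots,h_J$, supported in $[0,3N]$, such that for $j\ge1$
\begin{equation}\label{goal}
\|h_j\|_2^2\ll\frac{N\log Q_j}{L^2},\qquad\langle\cA_zh_j,h_j\rangle\ll Q_j^{-\delta/8}\frac N{L^2}.
\end{equation}
Lemma~\ref{l:width}(iii) then gives
\begin{equation}\label{tail}
\sum_{j=1}^J|\langle F,h_j\rangle|\ll\frac NL\sum_{j=1}^J(\log Q_j)^{-\delta/2}\ll(\log Q_0)^{-\delta/2}\frac NL .
\end{equation}

\smallskip
{\em The sequence $\nu$.} Take $Y=D$ and let $\nu_j$ be the part of $\nu$ with frequencies of level $j$. Summing geometric series, we get
\[
\|\nu_j\|_2^2\ll NV(P)^2\sum_{q\le Q_j}\frac1{\varphi(q)}+D^{O(1)}\ll\frac{N\log Q_j}{L^2}.
\]
In the same way, using Lemma~\ref{l:eq} and then~\eqref{level},
\[
\langle\cA_z\nu_j,\nu_j\rangle=N\sum_{\xi\text{ of level }j}|\gamma_\xi|^2\fm(\xi)+O\big(D^{O(1)}N^{1-c_0}\big)\ll Q_j^{-\delta}\frac N{L^2}.
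\]
So~\eqref{goal} holds for $h_j=\nu_j$.

\smallskip
{\em The sequence $g$.} Take $Y=N^\beta$, with $\beta>0$ small in terms of $Z,R,\delta,\vep,\kappa$. Fix a smooth even function $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$. For $v\in\T$ put
\[
\phi_\xi(v)=\phi\big(q_\xi Y\|v-\xi\|_{\R/\Z}\big),\qquad\Omega_j=\prod_{q_\xi\le Q_j}(1-\phi_\xi),
\]
and let $\chi_0=1-\Omega_0$, $\chi_j=\Omega_{j-1}-\Omega_j$. By Dirichlet's theorem $\Omega_J=0$, so $\sum_j\chi_j=1$. The function $0\le\chi_j\le1$ is supported on the arcs $I_\xi$ of level $j$. Since the arcs have bounded overlap, its $k$-th derivative is $O_k((Q_jY)^k)$.

Let $\Pi_j$ be the multiplier whose symbol $\tilde\chi_j$ is the Fourier series of $\chi_j$ truncated at $Q_jY^{1+\delta}$. Then $\tilde\chi_j=\chi_j+O(N^{-10})$. Hence $g=\sum_j\Pi_jg$ up to a negligible error, and $\Pi_jg$ is supported in $[0,3N]$. Since $\|g\|_2^2\ll N/L$, the first bound in~\eqref{goal} for $h_j=\Pi_jg$ follows from Lemma~\ref{l:res}.

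For the second bound consider $\mathcal B_y=\Pi_j\cA_y\Pi_j$. Its matrix has the form $\mathcal B_y(t,t+s)=\Psi_s(R^ty)$, where $|s|\le S\ll Q_jY^{1+\delta}$ and the $\Psi_s$ have Lipschitz norms $Y^{O(1)}$. As $0\le\mathcal B_y\le2$, we have
\[
\sum_s|\Psi_s(y)|^2=\mathcal B_y^2(0,0)\le2\Psi_0(y).
\]
Integrating and using~\eqref{level}, we obtain
\[
\sum_s\|\Psi_s\|_2^2\le2\int_\T\tilde\chi_j^2\,\fm\ll\frac{Q_j^{1-2\delta}}{Q_{j-1}Y}\le\frac{Q_j^{-\delta}}Y .
\]
So Proposition~\ref{p:det} applies to the functions $\Psi_s-\int\Psi_s$, with $\sigma^2\asymp Q_j^{-\delta}/Y$. Here $S\sigma^4\ll Q_j^{1-2\delta}Y^{\delta-1}\le Y^{-\delta}$. Thus for each $i$
\[
\langle\cA_z\Pi_jg_i,\Pi_jg_i\rangle=\int_\T\tilde\chi_j^2\,\fm\,|\widehat g_i|^2+O\big(N^{1+o(1)}Y^{-\delta/4}\big).
\]
By Lemma~\ref{l:arc} and~\eqref{level}, the integral is
\[
\ll Q_j^{1-2\delta}Q_{j-1}^{-1+\delta/2}N/L^4\le Q_j^{-\delta/2}N/L^4 .
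\]
Therefore $\|\cA_z^{1/2}\Pi_jg_i\|_2^2\ll Q_j^{-\delta/8}N/L^4$. There are $O(L)$ indices $i$, and the triangle inequality gives~\eqref{goal}.

\subsection{Small denominators and the end of the proof}
Take $Q_0$ so large that the left side of~\eqref{tail} is at most $\kappa N/L$ in both cases. By Lemma~\ref{l:dec}, for large $N$,
\begin{equation}\label{red}
\sum_{N<p\le2N}F(p)=\langle F,\nu_0-\Pi_0g\rangle+O(\kappa N/L),
\end{equation}
with an absolute implied constant. From now on $\kappa$ and $Q_0$ are fixed and $N\to\infty$. Write
\[
f(T^tx)=F^\sharp(t)+F^\flat(t),\qquad F^\sharp(t)=\sum_{q_\xi\le Q_0}f_\xi(x)e(\xi t).
\]
Since $f_\xi\circ T=e(\xi)f_\xi$, condition~\eqref{rat} gives, for $q_\xi\le Q_0$,
\begin{equation}\label{flat}
\lim_{n\to\infty}\ \sup_{x,t}\Big|\frac1n\sum_{i<n}e(-i\xi)F^\flat(t+i)\Big|=0 .
\end{equation}

The arcs of level $0$ are disjoint, so $\chi_0=\sum_{q_\xi\le Q_0}\phi_\xi$. Accordingly, $\nu_0-\Pi_0g$ is a sum of sequences $h_\xi$, $q_\xi\le Q_0$, supported in $[0,3N]$. By Lemma~\ref{l:dec}(i), Lemma~\ref{l:res} and $|I_\xi|\to0$,
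\[
\|h_\xi\|_2\ll\sqrt N/L,\qquad\|h_\xi(\cdot+i)-e(i\xi)h_\xi\|_2=o(\sqrt N/L)\quad\text{for each fixed }i .
\]
It follows that, for each fixed $n$,
\[
\langle\omega F^\flat,h_\xi\rangle=\Big\langle\frac1n\sum_{i<n}e(-i\xi)(\omega F^\flat)(\cdot+i),h_\xi\Big\rangle+o(N/L).
\]
The function $\omega$ is constant on $[t,t+n)$ for all but $o(N)$ values $t\in[0,3N]$. By~\eqref{flat} and the Cauchy--Schwarz inequality, $\langle\omega F^\flat,h_\xi\rangle=o(N/L)$. So we may replace $F$ by $\omega F^\sharp$ on the right side of~\eqref{red}.

Take first $\omega=1$, and let $\mathfrak S_{Q_0}(x)=\sum_{q_\xi\le Q_0}\frac{\mu(q_\xi)}{\varphi(q_\xi)}f_\xi(x)$. Since $\chi_0(\xi)=1$ for $q_\xi\le Q_0$, Lemma~\ref{l:dec} gives
\begin{gather*}
\langle F^\sharp,\nu_0-\Pi_0g\rangle=\mathfrak S_{Q_0}(x)\big(NV(P)-\widehat g(0)\big)+o(N/L),\\
NV(P)-\widehat g(0)=(1+O(\kappa))\big(\pi(2N)-\pi(N)\big).
\end{gather*}
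Hence the average of $f(T^px)$ over $N<p\le2N$ equals $(1+O(\kappa))\mathfrak S_{Q_0}(x)+O(\kappa)$. This average is bounded by $1$, so $\mathfrak S_{Q_0}=O(1)$ and
\[
\limsup_{N\to\infty}\ \sup_x\Big|\frac1{\pi(2N)-\pi(N)}\sum_{N<p\le2N}f(T^px)-\mathfrak S_{Q_0}(x)\Big|\ll\kappa .
\]
This holds for every small $\kappa$ and all $Q_0$ large in terms of $\kappa$. Thus $\mathfrak S_{Q_0}$ and the dyadic averages converge uniformly to the same limit. Summing over dyadic intervals gives the first assertion of Theorem~B.

If $T$ is totally uniquely ergodic, apply the above to a multiple of $f-\int f$, which is narrow with a smaller $\delta$. Now $F^\sharp=0$, so
\[
\sum_{N<p\le2N}\omega(p)\Big(f(T^px)-\int f\Big)=o(N/L)
\]
uniformly in $x$, $H$ and $\omega$. Sum over dyadic intervals and choose the values of $\omega$ to match the arguments of the inner sums in~\eqref{short}. This proves~\eqref{short}.\qed

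\appendix
\section{The width of skew products (proof of Corollary~C)}\label{s:app}
It is enough to find narrow functions which span a dense subspace of $C(X)$. In each case we show that $W_\delta(f,n)\ll n^{-2\delta}$ for small $\delta$. Fix $z\in Z$, let $z'\in B(z,n^{-1/\delta})$, and let $\beta$ be the H\"older exponent.

(a) Let $f$ be Lipschitz. Changing the fiber maps one at a time, we get for $i<n$
\[
d\big(T^i(z',y'),T^i(z,y)\big)\ll n^\lambda d(y,y')+n^{O(1)}d(z,z')^\beta,
\]
where the exponent $O(1)$ does not depend on $\delta$. Let $y$ run over an $n^{-\lambda-\delta}$-net in the fiber. The vectors $(f(T^i(z,y)))_{i<n}$ span a space of dimension $O(n^{(\lambda+\delta)d})$, which is at most $n^{1/2-\delta}$ for small $\delta$ and large $n$. Every orbit segment starting over $z'$ is within $O(n^{-\delta})$ of one of these vectors in each coordinate.

(b) Let $f(z,y)=f_1(z)f_2(y)$, where $f_1$ is Lipschitz and $f_2$ is Lipschitz along the flow. Such $f_2$ are dense, as one sees by averaging over short pieces of orbits. Write $\phi^{(i)}$ for the Birkhoff sums, and consider the vectors
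\[
\Big(f_1(R^iz)\,v\big(\lfloor n^\delta\phi^{(i)}(z)\rfloor\big)\Big)_{i<n},\qquad v:\Z\to\C .
\]
They form a space of dimension $O(n^{\lambda+\delta})$. The choice $v(k)=f_2(S_{k/n^\delta}\,y)$ approximates $f(T^i(z',y))$ within $O(n^{-\delta})$ for all $i<n$.

(c) Let $f$ depend on finitely many coordinates. Over $B(z,n^{-1/\delta})$ there are $O(n^\lambda)$ different vectors $(f(T^ix))_{i<n}$. Taking their span, we see that $W_\delta(f,n)=0$ for large $n$.\qed

\end{document}
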